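\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill\rule{2mm}{2mm}\par\medskip}

\newcommand{\bb}{\textsc{Batch}($b$)\xspace}
\newcommand{\algo}[1]{Algorithm \textsc{#1}}
\newcommand{\cost}{\mathrm{cost}}

\title{The Complexity of Minimizing Total Completion Time\\ on a Bounded Batching Machine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A batching machine runs up to $b$ jobs together, and a batch takes as
long as its longest job. Whether the total completion time of $n$ jobs
on such a machine can be minimized in polynomial time has been open
since the 1990s.

We show that, under standard hypotheses, the problem is neither
polynomial nor NP-hard. We first solve it exactly in time
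$n^{O(\log b)}$, and then in time $n^{O(\log n/\log\log n)}$. The
previous bounds were $n^{O(b)}$ and $n^{O(\sqrt n)}$. Next, we prove
that it has no polynomial algorithm, no pseudo-polynomial algorithm and
no FPTAS, unless FPT${}={}$W[1]. Under the Exponential Time Hypothesis,
the exponent $\log n/\log\log n$ is optimal up to a constant factor.
\end{abstract}

\section{Introduction}

An instance of the \emph{bounded batching} problem consists of $n$ jobs
with positive lengths $p_1\le p_2\le\dots\le p_n$ and an integer
capacity $b\le n$. A schedule partitions the jobs into \emph{batches}
of at most $b$ jobs, and runs the batches one after another from time
zero. The length of a batch is the length of its longest job, and all
its jobs complete when it ends. The goal is to minimize the sum of the
completion times of the jobs.

We call this problem \bb; the capacity is part of the input. In
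three-field notation it is
$1\,|\,p\mbox{-batch},\,b<n\,|\,\sum C_j$.\\

\noindent{\bf Motivation.} The model comes from the burn-in ovens of
semiconductor testing \cite{LUM92}. Each circuit must stay in the oven
for a prescribed minimum time, the oven holds a limited number of
circuits, and a load cannot be interrupted. Total completion time
measures the average time that a circuit spends at this stage. The
problem is one of the most basic in batch scheduling; see the surveys
\cite{PK00,FM22}.

Minimizing the makespan on this machine is easy, since one can sort the
jobs and fill the batches starting from the longest job. For total
completion time it may pay to leave a batch partly empty, and then to
postpone it behind longer batches that are full. This is the source of
the difficulty.\\

\noindent{\bf Related Work.} Chandru, Lee and Uzsoy \cite{CLU93a}
showed that the batches may be taken to be consecutive in the sorted
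order, and gave a branch-and-bound algorithm. For $m$ distinct lengths,
algorithms exponential in $m$ appear in \cite{CLU93b,HL97,BGH98}.

Brucker et al.\ \cite{BGH98} solved the problem without a capacity in
$O(n\log n)$ time. For \bb they gave an $O(n^{b(b-1)})$ dynamic program
that remembers the postponed batches, and they left the complexity for
arbitrary $b$ open. Poon and Yu \cite{PY04} obtained the bounds
$O(n^{6b})$ and $n^{O(\sqrt n)}$. To our knowledge these are the best
known bounds for exact algorithms, and no hardness result is known.
Hochbaum and Landy \cite{HL97} gave a $2$-approximation, and Deng et
al.\ \cite{DFLL02} gave a PTAS.

Bampis, Kononov, Lucarelli and Milis \cite{BKLM09} studied bounded
max-colorings. These are schedules for the same machine, with conflicts
between jobs and with the makespan as objective. Our work has parallels with two of
their ideas. Their algorithms cut a sorted list into consecutive
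classes, which controls the weights of all classes at once. Their
hardness proof for trees fills the classes with padding, so that the
class weights are forced and the information is carried by the few
places left below the bound $b$. We have no conflict graph with which
to build gadgets, so these few places have to carry the whole
reduction.

A quasi-polynomial complexity is also known for max-coloring of trees
\cite{ANP14}, for different reasons. Table~\ref{tab:results} compares
the earlier results on \bb with ours.

\begin{table}[htb]
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
 & Earlier & Upper bound & Lower bound\\
\hline\hline
Exact, by $b$ & $O(n^{6b})$ \cite{PY04} & {\boldmath$n^{O(\log b)}$} &
 {\bf not polynomial}$^{*}$\\
\hline
Exact, by $n$ & $n^{O(\sqrt n)}$ \cite{PY04} &
 {\boldmath$n^{O(\log n/\log\log n)}$} &
 {\bf no} {\boldmath$n^{o(\log n/\log\log n)}$}$\,^{**}$\\
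\hline
Approximate & PTAS \cite{DFLL02} & PTAS \cite{DFLL02} &
 {\bf no FPTAS}$^{*}$\\
\hline
\end{tabular}
\end{center}
\caption{Results for \bb, with the new ones in bold.
$^{*}$Unless FPT${}={}$W[1]. $^{**}$Under the Exponential Time
Hypothesis (ETH).}
\label{tab:results}
\end{table}

\noindent{\bf Our results and organization of the paper.}
Section~\ref{sec:prelim} proves an exchange lemma on which both our
upper and lower bounds rest. In Section~\ref{sec:alg} we deduce that at
most $\lceil\log b\rceil$ batches need to be postponed at any moment.
This gives an $n^{O(\log b)}$ algorithm, which we then refine to run in
time $n^{O(\log n/\log\log n)}$. Hence \bb is not NP-hard unless all of
NP can be solved in quasi-polynomial time. In Section~\ref{sec:hard} we
reduce \textsc{Clique} to \bb. The reduction rules out a polynomial
algorithm unless FPT${}={}$W[1], and matches our upper bound under ETH.

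\section{Preliminaries and Notation}
\label{sec:prelim}

Our lower bounds use the following known facts.

\begin{theorem}\label{th:known}
\begin{itemize}
\item[]
\item[(i)] Unless FPT${}={}$W[1], there is no computable $f$ such that
the existence of a $k$-clique in a $\nu$-vertex graph can be decided in
time $f(k)\nu^{O(1)}$ \emph{\cite{DF95}}.
\item[(ii)] Under ETH, $3$-colorability of $N$-vertex graphs cannot be
decided in time $2^{o(N)}$ \emph{\cite{IPZ01}}.
\end{itemize}
\end{theorem}

\noindent{\bf Our notation.} Logarithms are binary,
$z^+=\max\{z,0\}$, and running times omit a factor polynomial in the
input size. We assume $b\ge2$. A batch $B$ has length $p(B)$ and size
$|B|$. It is \emph{full} if $|B|=b$ and \emph{partial} otherwise. Its
\emph{position} is
\[
x(B)=b\,p(B)/|B|,
\]
so the position of a full batch is its length. In a given schedule,
$W(B)$ is the number of jobs in $B$ and in the batches that run after
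it. The schedule costs $\sum_B p(B)W(B)$.

A partition is \emph{ordered} if each batch is an interval of job
indices. The last index of a batch is a \emph{cut}. We say that $B$
\emph{precedes} $B'$ if it has smaller indices; this need not be the
order in which they run. The next proposition is well known
\cite{Smith56,CLU93a}.

\begin{proposition}\label{prop:smith}
Every order of nondecreasing positions is optimal for a given
partition, and costs
\begin{equation}\label{eq:cost}
\sum_B p(B)|B|+\sum_{\{B,B'\}}\min\{p(B)|B'|,\;p(B')|B|\},
\end{equation}
where the second sum is over pairs of distinct batches. Moreover, some
optimal partition is ordered.
\end{proposition}
\begin{proof}
A pair contributes $p(B)|B'|$ if $B$ runs first. Sorting by position
attains the smaller contribution for every pair. Now list the batches
of any partition by nondecreasing length. If the first $i$ of them
contain $t$ jobs, then the $i$-th has length at least $p_t$. So in the
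ordered partition with the same sizes no batch is longer, and
(\ref{eq:cost}) is nondecreasing in the lengths.
\end{proof}

We regard (\ref{eq:cost}) as a function of the lengths and sizes alone.
Lengthening one batch by $\ell$ increases it by at most $\ell n$.

Let $B$ precede $B'$ in an ordered partition. To \emph{shift} $d$ jobs
from $B$ to $B'$ is to pass to the ordered partition in which their
sizes are $|B|-d$ and $|B'|+d$ and all other sizes are unchanged. An
empty batch is dropped. No cut increases, so no batch gets longer.

Among the optimal ordered partitions, fix one with the fewest batches
and, subject to this, with the least sum of cuts. We call it
\emph{canonical}. Every shift applied to it must strictly increase its
cost.

\begin{lemma}\label{lem:exchange}
If $B$ precedes a partial batch $B'$ in the canonical partition, then
\[
\frac{p(B)}{|B|}<\frac{p(B')}{\min\{b,\,|B|+|B'|\}}.
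\]
In particular, $p(B)<p(B')$ and $x(B)<x(B')$.
\end{lemma}
\begin{proof}
Write $(p,s)$ and $(p',s')$ for the lengths and sizes of $B$ and $B'$.
Let $d=\min\{s,b-s'\}\ge1$ and $u=s'+d=\min\{b,s+s'\}$. Note that
$u\ge s$ and $u\ge s'$. Suppose that $p/s\ge p'/u$. We show that
changing the sizes to $s-d$ and $u$, with all lengths kept, does not
increase (\ref{eq:cost}). Then neither does the shift of $d$ jobs,
which is a contradiction.

Let $A$ be a third batch and $\lambda=|A|/p(A)$. Its term with $B$
decreases by
\[
p(A)\bigl(\min\{\lambda p,s\}-\min\{\lambda p,s-d\}\bigr)
=p(A)\bigl(d-(s-\lambda p)^+\bigr)^+ .
\]
In the same way, its term with $B'$ increases by
$p(A)(d-(u-\lambda p')^+)^+$. The increase is at most the decrease,
because
\[
(s-\lambda p)^+=s(1-\lambda p/s)^+\le u(1-\lambda p'/u)^+
=(u-\lambda p')^+ .
\]
The terms that involve only $B$ and $B'$ originally sum to
$ps+p's'+\min\{ps',p's\}$. Afterwards they sum to at most
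$p(s-d)+p'u+p'(s-d)$. The first quantity minus the second is
$\min\{pu-p's,\;pd\}\ge0$.
\end{proof}

The consequence $x(B)<x(B')$ is already known from \cite{BGH98}. What
we need in addition is the larger denominator on the right-hand side.

\section{Exact Algorithms}
\label{sec:alg}

We build a schedule by forming the batches in the order of their
indices, and keeping the postponed ones in a queue. We first bound the
length of the queue. Then we show how to avoid storing it when it is
long.

\subsection{A simple queue algorithm}

A \emph{state} is a triple $(t,c,Q)$. Here jobs $1,\dots,t$ have been
put into batches, $c$ jobs have been run, and $Q$ is the first-in
first-out queue of the batches formed but not yet run. There are three
operations.
\begin{itemize}
\item \emph{Fill}: form a batch from the next $b$ jobs and run it at
once. This costs $p_{t+b}(n-c)$ and adds $b$ to both $t$ and $c$.
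\item \emph{Push}: form a batch from the next $s$ jobs, where
$1\le s<b$, and append it to $Q$. This is free and adds $s$ to $t$.
\item \emph{Pop}: remove the first batch $B$ of $Q$ and run it. This
costs $p(B)(n-c)$ and adds $|B|$ to $c$.
\end{itemize}
Any sequence of operations from $(0,0,\emptyset)$ to $(n,n,\emptyset)$
yields a schedule of the same cost.

The \emph{canonical sequence} forms the batches of the canonical
partition. Just before it forms a batch $B$, it pops all queued batches
of position at most $p(B)$. At the end it pops the remaining ones. This
is well defined because positions increase along the queue, by
Lemma~\ref{lem:exchange}.

\begin{lemma}\label{lem:queue}
The canonical sequence yields an optimal schedule. Its queue always
consists of at most $\lceil\log b\rceil$ consecutive partial batches.
Their lengths are within a factor $b$ of each other, and any two
neighbors in the queue have fewer than $b$ jobs together.
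\end{lemma}
\begin{proof}
A batch that is not yet formed has position at least the length of the
next batch to be formed. So whenever a batch is run, it has the least
position among all batches not yet run. The schedule is therefore
optimal by Proposition~\ref{prop:smith}.

Let $y$ be the length of the last batch in the queue. Every queued
batch $B$ satisfies $p(B)\le y<x(B)\le b\,p(B)$, since it was not
popped before the last one was pushed. This proves the claim on
lengths. Let $(p,s)$ and $(p',s')$ be the lengths and sizes of two
neighbors, in this order. Then $p/s>y/b\ge p'/b$. Hence
Lemma~\ref{lem:exchange} forces $s+s'<b$ and $p'>p(s+s')/s$, and so
\[
\frac{p'^2}{s'}>\frac{(s+s')^2}{ss'}\cdot\frac{p^2}{s}
\ge4\,\frac{p^2}{s}.
\]
Every queued batch has $sy/b<p\le y$, and thus
$y^2/b^2<p^2/s\le y^2$. A queue of $r$ batches therefore satisfies
$4^{r-1}<b^2$, which gives $r\le\lceil\log b\rceil$.
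\end{proof}

\noindent\algo{Queue}\texttt{
\\1. List the states whose queue has at most $\lceil\log b\rceil$ batches;
\\2. Join them by arcs that represent the operations and their costs;
\\3. Return a cheapest path from $(0,0,\emptyset)$ to $(n,n,\emptyset)$;
}\\

A queued batch is described by two indices, so there are
$n^{O(\log b)}$ states. By Lemma~\ref{lem:queue}, \algo{Queue} finds an
optimal schedule in time $n^{O(\log b)}$.

\subsection{A scheme with concurrent rounds}

Assume that $n$ exceeds a suitable constant, and let
$w=\lceil3\log n/\log\log n\rceil$. A state is \emph{short} if its
queue has at most $w$ batches, and \emph{long} otherwise.

Divide the canonical sequence into \emph{rounds}, as follows. A round
that starts with an empty queue consists of one operation. Any other
round lasts until all batches of its initial queue have been popped.
Thus each round pops exactly the batches pushed in the previous round.

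\begin{lemma}\label{lem:long}
At most $w$ rounds end in a long state.
\end{lemma}
\begin{proof}
Call $(N,N')$ a \emph{small pair} if $N$ and $N'$ are consecutive
partial batches of the canonical partition and $|N|+|N'|\le b$. Shift
all jobs from $N$ to $N'$, and run the resulting batch in the place of
$N$. No other batch has its length or its value of $W$ increased. So
the cost changes by at most $(p(N')-p(N))W(N)-p(N')W(N')$, and
optimality gives
\[
W(N')\le\bigl(1-p(N)/p(N')\bigr)W(N).
\]
The values of $W$ lie in $[1,n]$ and decrease along the partial
batches. Hence the sum of $p(N)/p(N')$ over all small pairs is at most
$\ln n$.

Let $\tau=\sqrt{\log n}$, and call a small pair \emph{slow} if
$p(N')\le\tau p(N)$. There are at most $\tau\ln n$ slow pairs. By
Lemma~\ref{lem:queue}, a long queue contains at least $w$ small pairs,
of which at most $\log b/\log\tau\le2\log n/\log\log n$ are not slow.
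So it contains at least $\log n/\log\log n$ slow pairs. The queues at
the ends of different rounds are disjoint. Hence at most
$\tau\log\log n\le w$ of them are long.
\end{proof}

An \emph{$R$-segment} from state $S$ to state $S'$ is a sequence of
operations from $S$ to $S'$ that can be divided into $R$ pieces with
the following property. The first piece pops exactly the queue of $S$,
and each later piece pops exactly what the previous piece pushes. The
last piece then pushes exactly the queue of $S'$.

\begin{lemma}\label{lem:segment}
For short states $S,S'$ and $R\le w+1$, a cheapest $R$-segment from $S$
to $S'$, if there is one, can be found in time $n^{O(w)}$.
\end{lemma}
\begin{proof}
Enumerate the counters $(t,c)$ at the $R-1$ boundaries between pieces.
For each choice we execute the pieces concurrently, as a pipeline. A
configuration records
\begin{itemize}
\item the current counters of each piece;
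\item between any two consecutive pieces, a buffer with at most one
batch;
\item how much of the queue of $S$ has been popped, and how much of the
queue of $S'$ has been pushed.
\end{itemize}
A move is one operation of one piece. Its cost depends only on the
counters of that piece and on the batch that it runs. The first piece
pops from the queue of $S$, and any other piece pops from the buffer
before it. The last piece may push only the next batch of the queue of
$S'$. Any other piece pushes into the buffer after it, which must be
empty. We seek a cheapest path to the configuration in which all pieces
have their final counters, all buffers are empty, and both queues have
been used up. There are $n^{O(w)}$ configurations. Concatenating the
pieces of such a path gives an $R$-segment of the same cost.

Conversely, we claim that the pieces of any $R$-segment can be
interleaved in this way. Suppose that some piece is unfinished but none
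can move. If a piece waits to push, then the next piece is unfinished
and has a batch available to pop, so it also waits to push. This is
impossible for the last piece. Hence every unfinished piece waits to
pop. The first unfinished piece is then not piece $1$, its predecessor
has finished, and the buffer between them is empty. So it has no pop
left to perform, a contradiction.
\end{proof}

\noindent\algo{Rounds}\texttt{
\\1. For all short states $S,S'$ and all $R\le w+1$ do
\\2. $~$ Add an arc from $S$ to $S'$ for a cheapest $R$-segment, if any;
\\3. Return a cheapest path from $(0,0,\emptyset)$ to $(n,n,\emptyset)$;
}\\

Split the canonical sequence at every round that ends in a short state.
By Lemma~\ref{lem:long}, each part has at most $w+1$ rounds. So
\algo{Rounds} finds an optimal schedule, and by Lemma~\ref{lem:segment}
it takes time $n^{O(w)}$. We have proved the following.

\begin{theorem}\label{th:upper}
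The \bb problem can be solved exactly\\
(i) in time $n^{O(\log b)}$,\\
(ii) in time $n^{O(\log n/\log\log n)}$.
\end{theorem}

\section{Hardness}
\label{sec:hard}

We first reduce \textsc{Clique} to a minimization problem on sequences,
in which each variable interacts with variables a fixed distance behind
it. Then we simulate that problem with batches. A variable will be the
number of jobs left out of a partial batch. This number affects the
lengths of the full batches formed just after it. Much later, when the
partial batch is finally run, it also affects how many jobs are
waiting. The products of these two effects give the interactions.

\subsection{A problem on sequences}

Let $G$ be a graph on the vertices $0,\dots,\nu-1$, and let $k\ge2$.
Put $K=2k$, $T=6k^2$ and $D=2\nu^2$. The next construction follows the
Grid Tiling reduction of Marx \cite{Marx07}.

\begin{proposition}\label{prop:sequence}
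One can compute in polynomial time integer functions
$U_t,\varphi_t,\psi_t$ on $\{0,\dots,D\}$, for $1\le t\le T$, with
absolute values $O(\nu^4)$, such that
\[
H(v)=\sum_{t=1}^T\bigl(U_t(v_t)+v_{t-K-1}\,\varphi_t(v_t)
+v_{t-K}\,\psi_t(v_t)\bigr)
\]
is nonnegative on $\{0,\dots,D\}^T$ and attains $0$ if and only if $G$
has a $k$-clique. Here $\varphi_t\equiv0$ for $t\le K+1$ and
$\psi_t\equiv0$ for $t\le K$. Moreover, $\varphi_t(D)=\psi_t(0)=0$ for
all $t$.
\end{proposition}
\begin{proof}
Write each value as $z=2\nu\,a(z)+c(z)$ with $0\le c(z)<2\nu$, and call
it a \emph{code} if $a(z),c(z)<\nu$. For $0\le\alpha\le2k-2$ and
$0\le\beta\le k-1$, let $v[\alpha,\beta]$ be the variable of index
$1+\alpha(K+1)+\beta K$. These indices are distinct, since $\alpha<K$,
and they are at most $T$. Decreasing $\alpha$ or $\beta$ by one
decreases the index by $K+1$ or $K$, respectively. The other variables
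are unused.

For integers $z,y$, define
$E_\mu(z,y)=(z-\mu y)^2-\mathrm{dist}(z,\mu\mathbb Z)^2\ge0$. Then
$E_1(z,y)=0$ if and only if $z=y$. If $z$ is a code, then
$E_{2\nu}(z,y)=0$ if and only if $y=a(z)$. Let $H$ be the sum of the
following terms, over all indices for which they are defined:
\begin{itemize}
\item $1$ for each $v[\alpha,\beta]$ that is not a code;
\item $1$ for each $z=v[2i,j]$, unless either $i=j$ and $a(z)=c(z)$, or
$i\ne j$ and $a(z)c(z)$ is an edge of $G$;
\item $E_{2\nu}\bigl(v[2i,j-1],\;a(v[2i,j])\bigr)$;
\item $E_1\bigl(v[2i,j],\;2\nu\,c(v[2i+1,j])+a(v[2i+1,j])\bigr)$;
\item $E_{2\nu}\bigl(v[2i-1,j],\;c(v[2i,j])\bigr)$.
\end{itemize}
When all values are codes, the last three kinds of terms vanish exactly
when $v[2i+1,j]$ is $v[2i,j]$ with its coordinates swapped,
$a(v[2i,j])$ depends only on $i$, and $c(v[2i,j])$ depends only on $j$.
Hence $H$ attains $0$ exactly when $G$ has a $k$-clique.

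The only mixed term of $E_\mu(z,y)$ is $-2\mu zy$, so $H$ has the
stated form. Finally, subtract $\varphi_t(D)$ from $\varphi_t$ and add
$z\varphi_t(D)$ to $U_{t-K-1}(z)$. Treat $\psi_t(0)$ in the same way.
\end{proof}

We replace each variable by five \emph{stages}. Put $L=5T$ and
$\kappa=5K+2$. An integer $j\le L$ is \emph{fixed} if $j\le0$ or
$5\mid j$, and \emph{free} otherwise. A free stage $j$ is \emph{linked}
if $j\bmod5\in\{2,3,4\}$. A vector $r=(r_j)_{j\le L}$ with entries in
$\{0,\dots,D\}$ is \emph{admissible} if $r_j=0$ for all fixed $j$. It
is \emph{consistent} if, in addition, $r_{j-1}+r_j=D$ for all linked
$j$. Consistent vectors correspond to vectors $v$ by
\[
(r_{5t-4},\dots,r_{5t})=(v_t,\;D-v_t,\;v_t,\;D-v_t,\;0).
\]
Set $u_{5t-4}=U_t$, $\chi_{5t-4}=\varphi_t$ and
$\chi_{5t-1}(z)=\psi_t(D-z)$. Let all other $u_j$ and $\chi_j$ be zero,
and define
\[
\widehat H(r)=\sum_{j\ \mathrm{free}}
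\bigl(u_j(r_j)+r_{j-\kappa-1}\,\chi_j(r_j)\bigr).
\]
For $j=5t-4$ we have $j-\kappa-1=5(t-K-1)-2$, and for $j=5t-1$ we have
$j-\kappa-1=5(t-K)-4$. Hence $\widehat H(r)=H(v)$ for consistent $r$.
Also, $\chi_j(D)=0$ for all $j$, and $\chi_j\equiv0$ unless $j-\kappa$
is linked.

\subsection{The jobs}

Let $F$ be the least power of two for which $F\ge100\,\Gamma$, where
$\Gamma=(L+\kappa)\log F+2$. Then $F=O(k^3)$. Put
\[
P_j=F^j,\qquad \sigma=8D^2F^2,\qquad M=100DL,\qquad b=6\sigma F^\kappa .
\]
A \emph{block} is a set of $b$ jobs. The instance consists of
\emph{groups} and three kinds of blocks.
\begin{itemize}
\item \emph{Groups.} For $1\le j\le L$, group $j$ has $\sigma$ jobs of
length $P_j$.
\item \emph{Padding.} For every power of two $y$ in
$[P_1,P_{L+\kappa+1}]$, there are $M$ blocks of jobs of length $y$.
\item \emph{Hinges.} For every linked $j$ and every integer $s$ with
$|s-\sigma|<D$, there is one block of jobs of length $bP_j/s$. This
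length lies in $(5P_{j+\kappa},7P_{j+\kappa})$.
\item \emph{Markers.} For every free $j$ and every
$\delta\in\{1,\dots,D\}$, there is an A-marker with \emph{base length}
$(2+\frac{\delta}{D+1})P_j$ and a B-marker with base length
$(8+\frac{\delta}{D+1})P_j$. In a marker, $b-\delta$ jobs have the base
length. The other $\delta$ jobs are longer by an amount $\ell$, the
\emph{raise} of the marker.
\end{itemize}
The base length of any other block is the length of its jobs. The
raises $\ell^A_{j\delta}$ and $\ell^B_{j\delta}$ will be chosen in
Section~\ref{sec:raises}, subject to
\begin{equation}\label{eq:raise}
0\le\ell^A_{j\delta},\ \ell^B_{j\delta}\le\frac{2FP_j}{\sigma}
=\frac{P_j}{4D^2F}.
\end{equation}
There are at most $4DL$ hinges and markers, so
\begin{equation}\label{eq:size}
n\le bM\Gamma\le bMF/100 .
\end{equation}
Note also that $L\sigma+D\le b/2$ and $D\le\sigma/8$.

By (\ref{eq:raise}), we can sort the jobs so that every group and every
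block is an interval, and each group comes before the padding of the
same length. The \emph{level} of a job $t$ is the largest $j\le L$ with
$P_j\le p_t$. The jobs of level $j$ are group $j$ followed by whole
blocks. Each of these blocks starts just after an index congruent to
$j\sigma$; all congruences below are modulo $b$. The \emph{rank} of a
job is its place, from $1$ to $b$, in its block.

An admissible vector $r$ defines the following \emph{regular}
partition. It cuts group $j$ after its first $\sigma-r_j$ jobs, and it
cuts every block of level $j$ at rank $b-r_j$. Its partial batches are
$N_1,\dots,N_L$, where
\[
p(N_j)=P_j,\qquad |N_j|=\sigma+r_{j-1}-r_j .
\]
Each block gives one full batch. This batch has the base length of the
block, except that a marker with parameters $j,\delta$ adds its raise
when $r_j<\delta$.

\begin{lemma}\label{lem:regular}
If the raises satisfy (\ref{eq:raise}), then the canonical partition is
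regular.
\end{lemma}
\begin{proof}
We use two observations. First, at least $M$ batches have any given
padding length, because any $b$ consecutive indices contain a cut. By
Lemma~\ref{lem:exchange}, at least $M-1$ of them are full. Second, by
(\ref{eq:raise}), the raises of all markers of level at most $q$ sum to
at most $P_q/F$. So, by (\ref{eq:size}), lengthening batches by these
raises, each used at most once, costs at most
\begin{equation}\label{eq:loss}
bMP_q/100 .
\end{equation}
Let $N_1,\dots,N_m$ be the partial batches of the canonical partition,
in the order of their indices. There is at least one, since
$n\equiv L\sigma$.

\medskip\noindent\emph{Step 1: the sizes of the partial batches.}
Call $t$ a \emph{break} if $t=n$ or $p_t<p_{t+1}$. A break of level $q$
is congruent to $q\sigma-r$ for some $0\le r\le D$, and $r=0$ if $q$ is
fixed.

Let $i<m$, and consider the cuts of $N_i$ and of the full batches
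between $N_i$ and $N_{i+1}$. One of these cuts is a break. Otherwise,
increase all of them by one. No batch gets longer, $N_i$ gains a job
and $N_{i+1}$ loses one. Since $N_i$ runs before $N_{i+1}$ by
Lemma~\ref{lem:exchange}, the cost decreases, which is impossible.

Choose such a break $t_i$, and put $t_m=n$. Let $q_i$ be the level of
$t_i$, and write $t_i\equiv q_i\sigma-r_i$ as above. Put
$t_0=q_0=r_0=0$. Then $0=q_0<q_1\le\dots\le q_m=L$. The only partial
batch between $t_{i-1}$ and $t_i$ is $N_i$, so
\begin{equation}\label{eq:mod}
|N_i|\equiv(q_i-q_{i-1})\sigma+r_{i-1}-r_i .
\end{equation}

\medskip\noindent\emph{Step 2: if $q_i>q_{i-1}$, then $N_i$ ends in
group $q_i$.}
Write $q=q_i$, $s=|N_i|$ and $p=p(N_i)$, and let $e$ be the cut of
$N_i$. In this case (\ref{eq:mod}) is an equality, and
$7\sigma/8\le s\le b/2$. Let $t^*$ be the $(\sigma-r_i)$-th job of
group $q$. It is the first index of level $q$ congruent to $t_i$.
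Therefore $t^*\equiv e$ and $t_{i-1}\le t^*-s<t^*\le t_i$. We can thus
recut the jobs between $t_{i-1}$ and $t_i$ so that the partial batch
ends at $t^*$ and the other batches are full. We show that this
decreases the cost unless $e=t^*$.

Suppose that $e>t^*$. The batch preceding $N_i$ ends after $t^*$, so
$p>P_q$ by Lemma~\ref{lem:exchange}, and hence $p\ge2P_q$. The
recutting replaces the full batches ending at $t^*+hb-s$ by full
batches ending at $t^*+hb$, for $1\le h\le(e-t^*)/b$. These two indices
have ranks $b-r_i-s$ and $b-r_i$ in the same block of level $q$. So the
full batches get longer only by raises, while the length of the partial
batch drops to $P_q$. Consider the term of (\ref{eq:cost}) that pairs
the partial batch with a full batch of length $16P_{q+\kappa}$. Since
$16P_{q+\kappa}s\ge2bP_q$, this term drops from at least $2bP_q$ to
$bP_q$. The total gain is at least $(M-1)bP_q$, which exceeds
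(\ref{eq:loss}).

Suppose that $e<t^*$. Then $e$ has level less than $q$, so
$p\le P_q/2$. The recutting replaces each cut
$t\in\{e,e+b,\dots,t^*-b\}$ by $t+b-s$. Let $j$ be the level of $t$, so
that $q_{i-1}\le j<q$. The job $t$ lies in a block, with rank
$(q-j)\sigma-r_i$. The job $t+b-s$ lies in the same block, with rank
$b-(j-q_{i-1})\sigma-r_{i-1}$. So, apart from raises, the only effect
is to replace the length--size pairs $(p,s)$ and $(P_q,b)$ by $(p,b)$
and $(P_q,s)$.

This replacement does not increase the terms with any third batch,
because for all $\lambda>0$
\[
\min\{\lambda p,s\}+\min\{\lambda P_q,b\}\ \ge\
\min\{\lambda p,b\}+\min\{\lambda P_q,s\}.
\]
The terms that involve only the two batches decrease by
$bP_q-\max\{bp,sP_q\}\ge bP_q/2$. The terms with each other full batch
of length $P_q$ decrease by the same amount. The total gain is at least
$(M-1)bP_q/2$, which again exceeds (\ref{eq:loss}). Hence $e=t^*$.

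\medskip\noindent\emph{Step 3: $q_i\le q_{i-1}+1$.}
Keep the notation of Step 2, and suppose that $q\ge q_{i-1}+2$. Let
$t^\circ$ be the last job of group $q-1$, and put
\[
s^\circ=(q-1-q_{i-1})\sigma+r_{i-1}=s-(\sigma-r_i).
\]
Then $s^\circ\ge\sigma$, and so $s^\circ\ge s/2$. Create a new partial
batch of size $s^\circ$ that ends at $t^\circ$, and let $N_i$ keep only
its last $\sigma-r_i$ jobs. The cuts of the full batches in between
move from rank $b-s^\circ$ to rank $b$ in their blocks. So these
batches get longer only by raises.

Run the new batch first, and keep the order of the others. The new
batch costs $nP_{q-1}\le bMP_q/100$, and the raises cost at most
(\ref{eq:loss}). In return we save $s^\circ$ times the old completion
time of $N_i$. The largest power of two below $x(N_i)=bP_q/s$ is a
padding length and is at least $x(N_i)/2$. At least $M-1$ full batches
of that length ran before $N_i$. So we save at least
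$s^\circ(M-1)bP_q/(2s)\ge(M-1)bP_q/4$, a contradiction.

\medskip\noindent\emph{Step 4: $q_i\ne q_{i-1}$.}
By Steps 2 and 3, for every $q\in\{1,\dots,L\}$ the first index $i$
with $q_i=q$ gives a partial batch $N^q$ of length $P_q$, whose size is
within $D$ of $\sigma$. Suppose that $q_i=q_{i-1}=q$. If $q=L$, then
$r_{i-1}=r_i=0$ because $L$ is fixed, and (\ref{eq:mod}) contradicts
the fact that $N_i$ is partial. So $q<L$, the batch $N_i$ lies between
$N^q$ and $N^{q+1}$, and $P_q\le p(N_i)<P_{q+1}$.

By (\ref{eq:mod}), either $|N_i|\ge b-D$ or $|N_i|\le D$. In the first
case, Lemma~\ref{lem:exchange} for $N^q$ and $N_i$ gives
$p(N_i)>bP_q/(\sigma+D)>P_{q+1}$. In the second case, the same lemma
for $N_i$ and $N^{q+1}$ gives $P_q/D<P_{q+1}/(\sigma-D)$, that is,
$\sigma-D<DF$. Both conclusions are false.

Thus $m=L$ and $q_i=i$ for all $i$. The vector $r$ is admissible, and
by Step 2 the canonical partition is the regular partition that it
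defines.
\end{proof}

\subsection{The raises and the lower bounds}
\label{sec:raises}

Let $\cost(r)$ be the value of (\ref{eq:cost}) for the regular
partition of an admissible vector $r$. Let $Z=(k\nu)^{O(1)}$ be a
positive integer that bounds all values of $|u_j|$, $|\chi_j|$ and
$|\widehat H|$, and put $\eta=1/(4nZ)$.

\begin{lemma}\label{lem:tune}
One can compute in polynomial time rational raises satisfying
(\ref{eq:raise}), and a number $c^*$, such that
$\cost(r)=c^*+\eta\widehat H(r)$ for all consistent $r$, and
$\cost(r)\ge c^*+3/4$ for all other admissible $r$.
\end{lemma}
\begin{proof}
We first compute $\cost(r)$ for arbitrary raises satisfying
(\ref{eq:raise}). The position of $N_i$ lies in
$(5P_{i+\kappa},7P_{i+\kappa})$. The only full batches with lengths in
this interval come from the hinges of stage $i$. Consider the
\emph{reference order}, which sorts the full batches by length and puts
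each $N_i$ where a full batch of length $5P_{i+\kappa}$ would go. It
depends neither on $r$ nor on the raises. It agrees with the order of
positions, except on pairs formed by $N_i$ and one of its hinges. So
$\cost(r)$ is the cost of the reference order plus
$\sum_{i\ \mathrm{linked}}h_i(r_{i-1}-r_i)$, where
\[
h_i(d)=\sum_{|s-\sigma|<D}
\Bigl(\min\Bigl\{bP_i,\ \frac{bP_i}{s}(\sigma+d)\Bigr\}-bP_i\Bigr),
\qquad -D\le d\le D.
\]
The increment $h_i(d+1)-h_i(d)$ is the sum of $bP_i/s$ over the hinges
with $s>\sigma+d$. Hence the increments lie in $[0,14DP_{i+\kappa}]$,
and each is smaller than the previous one by at least $5P_{i+\kappa}$.

The batches $N_1,\dots,N_i$ contain $i\sigma-r_i$ jobs. So a batch that
has exactly $i$ partial batches before it in the reference order has
$W=\omega+r_i$, where $\omega$ depends neither on $r$ nor on the
raises. For an A-marker of level $j$, the variable here is
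$r_{j-\kappa-1}$, and for a B-marker it is $r_{j-\kappa}$. This remains
true for nonpositive subscripts. The corresponding constants
$\omega^A_{j\delta}$ and $\omega^B_{j\delta}$ lie in $[bM,n]$, because
the longest padding runs after all markers. Therefore
\begin{equation}\label{eq:regcost}
\cost(r)=c_0+\sum_{j\ \mathrm{free}}\lambda_jr_j
+\sum_{i\ \mathrm{linked}}h_i(r_{i-1}-r_i)
+\sum_{j\ \mathrm{free}}\ \sum_{\delta=r_j+1}^{D}X_{j\delta},
\end{equation}
where $c_0$ is a constant and
\[
X_{j\delta}=\ell^A_{j\delta}(\omega^A_{j\delta}+r_{j-\kappa-1})
+\ell^B_{j\delta}(\omega^B_{j\delta}+r_{j-\kappa}).
\]
Here $\lambda_j$ is $P_{j+1}$ plus the sum of the base lengths, over
all blocks, that lie in $(5P_{j+\kappa},5P_{j+\kappa+1})$. Write
$Y_j=P_{j+\kappa+1}$. The padding contributes between $MY_j$ and
$8MY_j$ to $\lambda_j$, and everything else contributes at most
$(6D+1)Y_j$. Thus $MY_j\le\lambda_j\le9MY_j$.

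\medskip\noindent\emph{The hinges enforce consistency.}
For linked $i$, let
\[
\Pi_i(r)=h_i(r_{i-1}-r_i)-\tfrac12h_i(2r_{i-1}-D)-\tfrac12h_i(D-2r_i).
\]
The first argument is the midpoint of the other two, and is at distance
$|r_{i-1}+r_i-D|$ from each. So $\Pi_i(r)=0$ if $r_{i-1}+r_i=D$.
Otherwise, the concavity of $h_i$ gives
$\Pi_i(r)\ge\frac52P_{i+\kappa}$. For free $j$, define
\[
g_j(z)=\lambda_jz+\tfrac12h_j(D-2z)+\tfrac12h_{j+1}(2z-D),
\]
where $h_i\equiv0$ if $i$ is not linked. The first two sums in
(\ref{eq:regcost}) together equal
$\sum_jg_j(r_j)+\sum_i\Pi_i(r)$. By the bounds on $\lambda_j$ and on
the increments of $h_i$, every increment of $g_j$ lies in
$[MY_j/2,\,10MY_j]$.

\medskip\noindent\emph{The markers cancel $g_j$ and add $\widehat H$.}
Fix a free $j$ and a value $\delta$, and omit the subscripts $j\delta$.
Put
\[
\alpha=g_j(\delta)-g_j(\delta-1)-\eta\bigl(u_j(\delta)-u_j(\delta-1)\bigr),
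\qquad
\beta=-\eta\bigl(\chi_j(\delta)-\chi_j(\delta-1)\bigr).
\]
By the choice of $\eta$, we have $MY_j/2-1\le\alpha\le10MY_j+1$ and
$|\beta|(n+D)\le1$.

If $j-\kappa$ is linked, choose
\[
\ell^A=\frac{\alpha+\beta(\omega^B+D)}{\omega^A+\omega^B+D},\qquad
\ell^B=\frac{\alpha-\beta\omega^A}{\omega^A+\omega^B+D}.
\]
Then $\ell^A-\ell^B=\beta$ and
$\ell^A\omega^A+\ell^B(\omega^B+D)=\alpha$, so
\begin{equation}\label{eq:X}
X=\alpha+\beta\,r_{j-\kappa-1}+\ell^B(r_{j-\kappa-1}+r_{j-\kappa}-D).
\end{equation}
If $j-\kappa$ is not linked, then $\beta=0$, and one of $j-\kappa-1$
and $j-\kappa$ is fixed. Choose $\ell^A=\alpha/\omega^A$ and $\ell^B=0$
if $j-\kappa-1$ is fixed, and $\ell^A=0$ and $\ell^B=\alpha/\omega^B$
otherwise. Then $X=\alpha$. In all cases the raises are nonnegative and
at most $12MY_j/(bM)=2FP_j/\sigma$, as (\ref{eq:raise}) requires.

The sum of $\alpha+\beta r_{j-\kappa-1}$ over $\delta>r_j$ telescopes.
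Since $\chi_j(D)=0$, it equals
\[
g_j(D)-\eta u_j(D)-g_j(r_j)
+\eta\bigl(u_j(r_j)+r_{j-\kappa-1}\chi_j(r_j)\bigr).
\]
It remains to account for the last term of (\ref{eq:X}), which occurs
only when $i=j-\kappa$ is linked. It vanishes if $r_{i-1}+r_i=D$. In
any case, by (\ref{eq:raise}), its sum over $\delta$ has absolute value
at most $D^2P_j/(4D^2F)\le P_{i+\kappa}$. Add this sum to $\Pi_i(r)$.
The result is $0$ if $r_{i-1}+r_i=D$, and at least $1$ otherwise.

Put $c^*=c_0+\sum_{j\ \mathrm{free}}(g_j(D)-\eta u_j(D))$. Then
$\cost(r)-c^*-\eta\widehat H(r)$ is $0$ for consistent $r$, and at
least $1$ for every other admissible $r$. Since
$\eta|\widehat H(r)|\le1/4$, the lemma follows.
\end{proof}

\begin{theorem}\label{th:lower}
For the \bb problem with integer lengths, the following hold.\\
(i) Unless FPT${}={}$W[1], it has no algorithm running in time
polynomial in $n$ and $p_n$. In particular, it has no polynomial
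algorithm and no FPTAS.\\
(ii) Under ETH, it has no algorithm running in time
$n^{o(\log n/\log\log n)}$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:sequence} and Lemmas~\ref{lem:regular}
and~\ref{lem:tune}, the optimum of our instance is $c^*$ if $G$ has a
$k$-clique, and at least $c^*+\eta$ otherwise. Multiply all lengths by
$4n^2/\eta$ and round them up to integers. The gap becomes $4n^2$, and
the rounding adds at most $n^2$ to the cost of any schedule. So the
optimum still decides whether $G$ has a $k$-clique.

We have $F=O(k^3)$, $\kappa=O(k)$ and $L=O(k^2)$. Hence
\[
n\le k^{O(k)}\nu^{O(1)},\qquad p_n\le k^{O(k^2)}\nu^{O(1)},
\]
and the instance can be built in time $k^{O(k)}\nu^{O(1)}$. An
algorithm polynomial in $n$ and $p_n$ would therefore contradict
Theorem~\ref{th:known}(i). An FPTAS would give such an algorithm,
because the optimum is an integer not exceeding $n^2p_n$. This proves
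(i).

For (ii) we use the standard grouping reduction from $3$-coloring
\cite{CHKX06}. Given a graph on $N$ vertices, divide its vertices into
$k=\lceil\sqrt{N/\log N}\,\rceil$ nearly equal parts. Let $G$ have a
vertex for each proper $3$-coloring of each part. Join two colorings of
different parts if together they are proper. Then
$\nu\le k\,3^{\lceil N/k\rceil}$, and $G$ has a $k$-clique exactly when
the given graph is $3$-colorable. The resulting instance of \bb has
\[
\log n=O(k\log k+N/k)=O(\sqrt{N\log N}),
\]
and is built in time $2^{o(N)}$. An algorithm with running time
$n^{o(\log n/\log\log n)}$ would solve it in time $2^{o(N)}$, contrary
to Theorem~\ref{th:known}(ii).
\end{proof}

Together, Theorems~\ref{th:upper} and~\ref{th:lower} show that, under
ETH, the complexity of \bb is $n^{\Theta(\log n/\log\log n)}$.

\end{document}
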